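\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{framed}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{oq}{Open Problem}

\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}}
\newcommand{\CONGEST}{\ensuremath{\mathsf{CONGEST}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Phase}{\textsc{Phase}}
\renewcommand{\subparagraph}[1]{\medskip\noindent\textbf{#1}}

\title{\bfseries A Tight Bound on the Node-Averaged Complexity\\ of Maximal Independent Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The worst-case cost of computing a maximal independent set (MIS) in the randomized \LOCAL{} model is now known almost exactly. Luby's algorithm takes $O(\log n)$ rounds, and Khoury and Schild recently showed that $\Omega(\log n/\log\log n)$ rounds are necessary. The number of rounds that a node needs \emph{on average} has remained open between $\Omega(\sqrt{\log n/\log\log n})$ and $O(\log n/\log\log n)$.

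In this work, we close this gap. Our main result is a randomized MIS algorithm with node-averaged complexity
\[
O\left(\min\left\{\frac{\log\Delta}{\log\log\Delta},\ \sqrt{\frac{\log n}{\log\log n}}\right\}\right)
\]
on all graphs with $n$ nodes and maximum degree $\Delta$. This matches the lower bound of Balliu, Ghaffari, Kuhn, and Olivetti in both parameters. It also gives a nearly quadratic separation between the node-averaged and the worst-case complexity of MIS.

We further determine what can be done in less time. Below the threshold $\Theta(\sqrt{\log n/\log\log n})$, the largest expected fraction of nodes that a $t$-round algorithm can guarantee to dominate with an independent set is $n^{-\Theta(1/t^2)}$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Computing a maximal independent set (MIS) has been a central problem of distributed graph algorithms since the work of Luby~\cite{Lub86} and of Alon, Babai, and Itai~\cite{ABI86}. The task is to select pairwise non-adjacent nodes such that every node is \emph{dominated}, that is, it is selected or has a selected neighbor. We study this task in the \LOCAL{} model, where the input graph is also the communication network and neighbors exchange messages of arbitrary size in synchronous rounds. Throughout, $n$ is the number of nodes and $\Delta$ is the maximum degree.

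The usual measure of an algorithm is the time at which its last node finishes. This says little about a typical node, which may finish much earlier. The \emph{node-averaged complexity} is instead the expected finishing time of a uniformly random node. For MIS, it is tied to a question raised by Luby's analysis. One iteration of his algorithm removes a constant fraction of the \emph{edges} in expectation. How long does it take to remove a constant fraction of the \emph{nodes}? We answer this question up to a constant factor. We first review what was known.

\subparagraph{Previous results on node-averaged complexity.}
The measure was introduced by Feuilloley~\cite{Feu17}, and Barenboim and Tzur~\cite{BT19} studied it for coloring problems. For locally checkable problems on bounded-degree trees, Balliu, Brandt, Kuhn, Olivetti, and Schmid~\cite{BBKOS23} showed that worst-case complexity $O(\log n)$ implies node-averaged complexity $O(\log^* n)$ deterministically and $O(1)$ with randomization. They later described the rest of the landscape on such trees~\cite{BBKOS24}.

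On graphs of unbounded degree, $(\Delta+1)$-coloring and $2$-ruling sets still have randomized node-averaged complexity $O(1)$~\cite{BT19,BGKO22}. Chatterjee, Gmyr, and Pandurangan~\cite{CGP20} asked whether the same holds for MIS. Balliu, Ghaffari, Kuhn, and Olivetti~\cite{BGKO22} showed that it does not. By adapting the construction of Kuhn, Moscibroda, and Wattenhofer (KMW)~\cite{KMW16}, they proved a lower bound of $\Omega(\tau(n,\Delta))$, where
\[
\tau(n,\Delta):=\min\left\{\frac{\log\Delta}{\log\log\Delta},\ \sqrt{\frac{\log n}{\log\log n}}\right\}.
\]
They also observed that an algorithm of Bar-Yehuda, Censor-Hillel, Ghaffari, and Schwartzman~\cite{BCGS17} has node-averaged complexity $O(\log\Delta/\log\log\Delta)$. The two bounds agree for $\Delta\le 2^{O(\sqrt{\log n\log\log n})}$, and \cite{BGKO22} leaves larger degrees open. To our knowledge, the best published upper bound in terms of $n$ alone is $O(\log n/\log\log n)$.

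\subparagraph{Worst-case complexity of MIS.}
For two decades, the worst-case complexity had essentially the same gap, between the KMW bound and the $O(\log n)$ rounds of \cite{Lub86,ABI86}. Khoury and Schild raised the lower bound first to $\Omega(\sqrt{\log n})$~\cite{KS25} and then to $\Omega(\log n/\log\log n)$~\cite{KS26}. The second result uses graphs that, unlike the KMW instances, are far from locally tree-like. So in the worst case, the truth lies near the upper end of the old gap. One might expect such graphs to give a nearly logarithmic lower bound for the average as well.

\subsection{Our Contributions}

Our main result is that the node-averaged complexity lies exactly at the lower end of the gap.

\begin{theorem}\label{thm:main}
There is a randomized \LOCAL{} algorithm that computes an MIS of every graph with node-averaged complexity $O(\tau(n,\Delta))$. The algorithm needs no knowledge of $n$ or $\Delta$, its output is always correct, and with high probability all nodes terminate within $O(\log n)$ rounds.
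\end{theorem}

The proof gives the same bound for any weighted average, provided that each node knows its own weight. Together with the lower bound of \cite{BGKO22}, we obtain the following.

\begin{corollary}\label{cor:tight}
The randomized node-averaged complexity of MIS is $\Theta(\tau(n,\Delta))$. As a function of $n$ alone, it is $\Theta(\sqrt{\log n/\log\log n})$.
\end{corollary}

Hence, for this measure, no graph is asymptotically harder than the locally tree-like instances of KMW type. Comparing with \cite{KS26}, the worst-case complexity of MIS as a function of $n$ is, up to a constant factor, at least the square of its node-averaged complexity.

We derive Theorem~\ref{thm:main} from a trade-off between time and the fraction of dominated nodes.

\begin{theorem}\label{thm:tradeoff}
For every integer $t\ge1$ and real $F\ge4$, there is a randomized $O(t)$-round algorithm that, given a graph $G=(V,E)$ with node weights $w\ge0$, always outputs an independent set. If $n\le F^{t^2}$ or $\Delta\le F^t$, then the expected weight of the dominated nodes is at least
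\[
\frac{t}{5(t+F)}\cdot w(V).
\]
\end{theorem}

Thus $O(t)$ rounds suffice to dominate an $\Omega(n^{-1/t^2})$ fraction of the nodes. The standard approach of solving the problem inside non-adjacent clusters of radius $t$~\cite{LS93} gives only $n^{-\Theta(1/t)}$. The exponents in Theorem~\ref{thm:tradeoff} are optimal up to constant factors.

\begin{theorem}\label{thm:lower}
There is a constant $C$ such that, for all integers $t\ge1$ and $\beta\ge16t$, there is a graph with at most $\beta^{Ct^2}$ nodes and maximum degree at most $\beta^{Ct}$ with the following property. For every randomized $t$-round algorithm that outputs an independent set, there is an assignment of identifiers under which the expected fraction of dominated nodes is at most $Ct^2\log\beta/\beta$.
\end{theorem}

Take $F=n^{\Theta(1/t^2)}$ and $\beta=\lfloor n^{1/(Ct^2)}\rfloor$ in the last two theorems. For suitable constants $t_0,c>0$ and all $t_0\le t\le c\sqrt{\log n/\log\log n}$, the best fraction that $t$ rounds can guarantee on graphs with at most $n$ nodes is then $n^{-\Theta(1/t^2)}$.

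The new part of this work is the algorithm. Theorem~\ref{thm:lower} uses the construction of \cite{KMW16,BGKO22} with a free parameter $\beta$, and we include a short proof for completeness.

\subsection{High-level Ideas and Challenges}

\subparagraph{Where the dependence on the degree comes from.}
In Ghaffari's algorithm~\cite{Gha16}, each node marks itself with some probability, and joins the independent set if no neighbor is marked. A node lowers its probability when its neighbors are likely to be marked, and raises it otherwise. The probabilities have to search a range of about $\Delta$. With steps of a factor $F$, as in \cite{BCGS17}, this takes about $\log_F\Delta$ iterations. We want to shrink the range.

\subparagraph{Letting clusters compete.}
In $O(t)$ rounds, one can partition a graph into clusters of radius $t$ such that a typical node is adjacent to only $K=n^{O(1/t)}$ clusters~\cite{MPX13,MPVX15,EN17}. Suppose that each cluster proposes an independent set of its own subgraph, and that all nodes of the cluster use the \emph{same} random threshold to decide whether to mark themselves. Then marked nodes of one cluster never conflict. Moreover, the probability that a cluster contains a marked neighbor of a node $x$ is governed by the maximum of the marking probabilities, and not by their sum. So $x$ faces only $K$ competitors, however large its degree is, and the search takes about $\log_FK$ iterations.

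\subparagraph{The cost of coordination.}
A proposal can become useless during the competition. For example, if a cluster is a large clique, then it proposes one node, and that node may be removed or outcompeted from outside. The center could choose a new proposal after every iteration, but each such update costs $t$ rounds. The total would be $t\cdot\log_FK\approx\log_F n$, and nothing would be gained. We therefore need proposals that are chosen once and remain useful whatever happens later.

\subparagraph{Balanced maximal independent sets.}
We show that every graph has a random MIS, together with an assignment of a dominator to each node, such that \emph{every node is the dominator of exactly one node in expectation} (Lemma~\ref{lem:balanced}). Consequently, if any $\varepsilon$ fraction of the nodes becomes unavailable, then in a fresh sample only an $\varepsilon$ fraction of the nodes lose their dominators in expectation. A center can draw all its samples at the start and then take no further part as a center. Each iteration uses only communication between neighbors, so the two costs add:
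\[
t+\log_FK\ \approx\ t+\frac{\log n}{t\log F}.
\]
We can afford $F=t$, and the sum is then minimized at $t=\Theta(\sqrt{\log n/\log\log n})$.

\section{Road Map}

\subparagraph{Preliminaries.} Section~\ref{sec:prelim} fixes the model and states the earlier results that we use.

\subparagraph{Preparing the clusters.} Section~\ref{sec:clusters} describes the clustering and proves that balanced maximal independent sets exist.

\subparagraph{The algorithm.} Section~\ref{sec:alg} presents the competition between clusters and proves Theorems~\ref{thm:tradeoff} and~\ref{thm:main}.

\subparagraph{Lower bound and open questions.} Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}, and Section~\ref{sec:open} lists some remaining problems.

\section{Preliminaries}\label{sec:prelim}

\subparagraph{Model and notation.}
The network is a finite simple graph $G=(V,E)$. Nodes have unique $O(\log n)$-bit identifiers and private randomness, and they all start in the same round. Message sizes and local computation are unrestricted. For the lower bound, we take the identifiers from $\{1,\dots,n^3\}$. We write $N(v)$ for the set of neighbors of $v$, and $N[v]=N(v)\cup\{v\}$. The set of nodes dominated by $S$ is $N[S]=\bigcup_{v\in S}N[v]$. For weights $w\colon V\to\mathbb{R}_{\ge0}$, we write $w(X)=\sum_{v\in X}w(v)$. In the expression $\tau(n,\Delta)$, we regard $n$ and $\Delta$ as upper bounds that exceed a large constant.

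\subparagraph{Node-averaged complexity.}
Let $T_v$ be the round in which $v$ terminates. From then on, its output is fixed and it sends no messages. As in \cite{BGKO22,BBKOS23}, the node-averaged complexity of an algorithm on a family of graphs is the maximum, over all instances in the family, of
\[
\frac1{|V|}\sum_{v\in V}\E[T_v].
\]

\subparagraph{Known results.}
Corollary~\ref{cor:tight} uses the following lower bound.

\begin{theorem}[\cite{BGKO22}]\label{thm:bgko}
Every randomized MIS algorithm has node-averaged complexity $\Omega(\tau(n,\Delta))$ on graphs with at most $n$ nodes and maximum degree at most $\Delta$. This holds even if nodes may keep communicating at no cost after fixing their outputs.
\end{theorem}

For the worst-case guarantee in Theorem~\ref{thm:main}, we use Luby's algorithm~\cite{Lub86}. Each of its iterations takes $O(1)$ rounds, selects an independent set, and removes the dominated nodes. It needs no global knowledge, and with high probability no node remains after $O(\log n)$ iterations.

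The last fact is needed only in Section~\ref{sec:lower}.

\begin{lemma}[\cite{Bol81,RV17}]\label{lem:fiid}
Let $d\ge3$, and give the nodes of the infinite $d$-regular tree independent and identically distributed labels. If a measurable rule maps the labels to an independent set and commutes with all automorphisms of the tree, then each node belongs to this set with probability $O(\log d/d)$.
\end{lemma}

\section{Clusters and Balanced Independent Sets}\label{sec:clusters}

Fix an integer $t\ge1$ and a real $F\ge4$.

\subsection{The Clustering}\label{ssec:clustering}

We use a discrete version of the random-shift clustering of Miller, Peng, and Xu~\cite{MPX13}. Let $b=F^t$. Each node $u$ independently draws $\delta_u\in\{0,\dots,t\}$ such that $\Pr[\delta_u\ge j]=b^{-j}$ for $0\le j\le t$. Each node $v$ chooses as its \emph{center} a node $u$ that maximizes $\delta_u-\dist(u,v)$, breaking ties by identifiers. A \emph{cluster} is the set of all nodes that chose a given center.

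Let $A(v)$ be the cluster of $v$, and let $\kappa(v)\ge1$ be the number of clusters that meet $N[v]$. Bounds like the following are known from spanner constructions~\cite{MPVX15,EN17}.

\begin{lemma}\label{lem:clustering}
Every node is within distance $t$ of its center. If $n\le F^{t^2}$ or $\Delta\le F^t$, then $\E[\kappa(v)]\le2F^{3t}$ for every node $v$.
\end{lemma}

\begin{proof}
The choice $u=v$ gives a non-negative value, so every maximizer $u$ satisfies $\dist(u,v)\le\delta_u\le t$.

If $\Delta\le b$, then $\kappa(v)\le b+1\le2b^3$. So assume that $n\le b^t$. For each $u$ in the component of $v$, let $m_u=\delta_u-\dist(u,v)$. Call $u$ \emph{close} if $m_u\ge m_{u'}-2$ for all $u'\ne u$, and call it the \emph{winner} if $m_u>m_{u'}$ for all $u'\ne u$. Moving from $v$ to a neighbor changes each distance by at most one. Hence the center of every node of $N[v]$ is close, and $\kappa(v)$ is at most the number of close nodes.

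Fix $u$ and all shifts other than $\delta_u$. If $u$ is close when $\delta_u=j\le t-3$, then it is the winner when $\delta_u=j+3$. Also, $\Pr[\delta_u=j]\le b^3\Pr[\delta_u=j+3]$. Therefore
\[
\Pr[u\text{ is close}]\le b^3\Pr[u\text{ is the winner}]+\Pr[\delta_u\ge t-2].
\]
The last term is at most $b^{2-t}$, and there is at most one winner. Summing over $u$ gives $\E[\kappa(v)]\le b^3+nb^{2-t}\le2b^3$.
\end{proof}

\subsection{Balanced Maximal Independent Sets}

\begin{definition}[balanced distribution]
Let $H$ be a graph with node set $U$ and weights $w\colon U\to\mathbb{R}_{\ge0}$. A \emph{proposal} is a pair $(I,\varphi)$, where $I$ is an MIS of $H$ and $\varphi\colon U\to I$ satisfies $\varphi(v)\in N[v]$ for all $v$. A distribution over proposals is \emph{balanced} if
\[
\E\big[w(\varphi^{-1}(y))\big]=w(y)\qquad\text{for every }y\in U.
\]
Here $\varphi^{-1}(y)$ is empty if $y\notin I$.
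\end{definition}

For example, consider a star with $m$ leaves and unit weights. Choosing the center with probability $1/(m+1)$, and otherwise choosing all leaves and assigning the center to a random leaf, is balanced.

\begin{lemma}\label{lem:balanced}
Every weighted graph has a balanced distribution.
\end{lemma}

\begin{proof}
Associate with each proposal the vector $z\in\mathbb{R}^U$ given by $z(y)=w(\varphi^{-1}(y))$. We must show that $w$ lies in the convex hull of these finitely many vectors. If it does not, then there is a vector $c\in\mathbb{R}^U$ such that $\langle c,z\rangle>\langle c,w\rangle$ for every proposal.

Process the nodes in non-decreasing order of $c$. If $v$ has no neighbor in $I$ yet, add $v$ to $I$ and set $\varphi(v)=v$. Otherwise, let $\varphi(v)$ be a neighbor that is already in $I$. This yields a proposal with $c(\varphi(v))\le c(v)$ for all $v$. Its vector satisfies
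\[
\langle c,z\rangle=\sum_{v\in U}w(v)\,c(\varphi(v))\le\sum_{v\in U}w(v)\,c(v)=\langle c,w\rangle,
\]
which is a contradiction.
\end{proof}

A node that knows $H$ and $w$ can find such a distribution by solving a finite linear program.

\section{An Algorithm with Optimal Node-Averaged Complexity}\label{sec:alg}

We first describe one phase of the algorithm without regard to communication. We then analyze how much weight it dominates. Finally, we give the distributed implementation and combine the phases.

\subsection{The Competition Algorithm}

Each cluster $A$ has a balanced distribution $\mu_A$ for the induced subgraph $G[A]$. These distributions stay fixed during the phase. The phase builds an independent set $S$ in $40t$ iterations. At the start of iteration $i$, the \emph{active} nodes are those in $W_i=V\setminus N[S]$, and each active node $y$ has a value $p_i(y)\in\{1,F^{-1},F^{-2},\dots\}$.

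For any node $x\in V$, any cluster $B\ne A(x)$, and any set $X\subseteq W_i$, define
\[
q_i(x,B,X):=\E_{(I,\varphi)\sim\mu_B}\Big[\max\big\{p_i(y): y\in I\cap N(x)\cap X\big\}\Big],
\]
where the maximum of the empty set is $0$. The \emph{load} of $x$ is
\[
\ell_i(x):=\sum_{B\ne A(x)}q_i(x,B,W_i).
\]
Note that the load is defined from the distributions $\mu_B$. It does not depend on the samples used in iteration $i$.

\begin{framed}
\noindent\textbf{Algorithm} $\Phase(t,F)$
\begin{enumerate}
\item Compute the clustering of Section~\ref{ssec:clustering}.
\item For each cluster $A$, fix a balanced distribution $\mu_A$ for $G[A]$. For $i=1,\dots,40t$, draw a proposal $(I_{A,i},\varphi_{A,i})\sim\mu_A$ and a uniform threshold $\theta_{A,i}\in[0,1]$, all independently. Together, these form the $i$th \emph{sample} of $A$.
\item Set $S=\emptyset$, $W_1=V$, and $p_1(x)=1$ for all $x$.
\item For $i=1,\dots,40t$:
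\begin{enumerate}
\item An active node $x$ is \emph{light} if $\ell_i(x)\le1/4$, and \emph{heavy} otherwise. Let $L_i$ be the set of light nodes.
\item A node $x$ is \emph{marked} if $x\in L_i\cap I_{A(x),i}$ and $\theta_{A(x),i}\le p_i(x)$.
\item Every marked node without a marked neighbor joins $S$. Set $W_{i+1}=V\setminus N[S]$.
\item For $x\in W_i$, set $p_{i+1}(x)=\min\{1,Fp_i(x)\}$ if $x$ is light, and $p_{i+1}(x)=p_i(x)/F$ if $x$ is heavy.
\end{enumerate}
\end{enumerate}
\end{framed}

The set $S$ is always independent. Nodes that join in the same iteration are not adjacent, and a node that joins was active, so it has no neighbor that joined earlier.

If all clusters are single nodes, this is a variant of the algorithms of \cite{Gha16,BCGS17}. Lemmas~\ref{lem:exposed} and~\ref{lem:waiting} below adapt their analysis to our notion of load.

\subsection{Bounding the Dominated Weight}

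Throughout this subsection, the clustering and the distributions $\mu_A$ are fixed. The \emph{history} before iteration $i$ consists of all samples with index less than $i$. It determines $W_i$, $p_i$, and $L_i$. Given the history, the $i$th samples of the clusters are independent and have their original distributions.

\begin{lemma}\label{lem:join}
Condition on the history before iteration $i$.
\begin{enumerate}
\item For every node $x$ and cluster $B\ne A(x)$, the probability that $B$ contains a marked neighbor of $x$ is $q_i(x,B,L_i)$.
\item Let $y$ be a node, and condition further on any value of the $i$th sample of $A(y)$ for which $y$ is marked. Then $y$ joins $S$ with probability at least $3/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cluster $B$ contains a marked neighbor of $x$ exactly if $\theta_{B,i}\le p_i(y)$ for some $y\in I_{B,i}\cap N(x)\cap L_i$. Given $I_{B,i}$, the probability of this is the largest of these values $p_i(y)$. This proves the first claim.

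For the second claim, $y$ has no marked neighbor in its own cluster, because $I_{A(y),i}$ is independent. The samples of the other clusters are unaffected by the conditioning. So $y$ has a marked neighbor with probability at most $\sum_{B\ne A(y)}q_i(y,B,L_i)\le\ell_i(y)$. This is at most $1/4$, since a marked node is light.
\end{proof}

\begin{definition}[ready, waiting, exposed]
Let $x$ be active in iteration $i$. It is \emph{ready} if it is light and $p_i(x)=1$, and it is \emph{waiting} otherwise. Independently of this, it is \emph{exposed} if
\[
\lambda_i(x):=\sum_{B\ne A(x)}q_i(x,B,L_i)\ \ge\ \frac1{8F}.
\]
Let $R_i$ be the set of ready nodes in iteration $i$, and let $e(x)$ be the number of iterations in which $x$ is exposed.
\end{definition}

We prove three facts. Exposed nodes have a good chance of becoming dominated. A node cannot wait for long unless it is often exposed. Finally, ready nodes dominate weight comparable to their own.

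\begin{lemma}\label{lem:exposed}
For every node $x$, we have $\E[e(x)]\le16F\cdot\Pr[x\text{ is dominated at the end of the phase}]$.
\end{lemma}

\begin{proof}
Condition on a history for which $x$ is exposed in iteration $i$. We show that $x$ becomes dominated in this iteration with probability at least $1/(16F)$. The lemma then follows by summing over $i$, because $x$ becomes dominated at most once.

For $B\ne A(x)$, let $M_B$ be the event that $B$ contains a marked neighbor of $x$. Let $J_B\subseteq M_B$ be the event that a neighbor of $x$ in $B$ joins $S$. The event $M_B$ depends only on the sample of $B$, so these events are independent. Write $a_B=\Pr[M_B]$. By Lemma~\ref{lem:join}, we have $\sum_Ba_B=\lambda_i(x)\ge1/(8F)$ and $\Pr[J_B]\ge\frac34a_B$.

If some $a_B$ is at least $1/(8F)$, we are done. Otherwise, by adding clusters one at a time, we find a family $\mathcal{B}$ for which $a:=\sum_{B\in\mathcal{B}}a_B$ lies in $[1/(8F),1/(4F)]$. By inclusion and exclusion, with the second sum ranging over unordered pairs of distinct clusters,
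\[
\Pr\Big[\bigcup_{B\in\mathcal{B}}J_B\Big]\ \ge\ \sum_{B\in\mathcal{B}}\Pr[J_B]-\sum_{\{B,B'\}\subseteq\mathcal{B}}\Pr[M_B\cap M_{B'}]\ \ge\ \frac34a-\frac{a^2}2\ \ge\ \frac a2\ \ge\ \frac1{16F}.\qedhere
\]
\end{proof}

The next lemma is where the number of adjacent clusters replaces the degree. Define
\[
h(x):=\big\lceil2\log_F(4\kappa(x))\big\rceil.
\]

\begin{lemma}\label{lem:waiting}
In every execution, a node $x$ is waiting in at most $2h(x)+6e(x)$ iterations.
\end{lemma}

\begin{proof}
In iteration $i$, the values of heavy nodes are divided by $F$, and those of light nodes are multiplied by at most $F$. Also, $W_{i+1}\subseteq W_i$. Hence, for every set $Y$ of nodes,
\[
\max_{y\in Y\cap W_{i+1}}p_{i+1}(y)\ \le\ \frac1F\max_{y\in Y\cap W_i}p_i(y)+F\max_{y\in Y\cap L_i}p_i(y).
\]
The left side is also at most $F\max_{y\in Y\cap W_i}p_i(y)$. Apply both bounds to $Y=I\cap N(x)$, take the expectation over $\mu_B$, and sum over $B\ne A(x)$. We obtain
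\begin{equation}\label{eq:load}
\ell_{i+1}(x)\le\frac{\ell_i(x)}F+F\lambda_i(x)\qquad\text{and}\qquad\ell_{i+1}(x)\le F\ell_i(x).
\end{equation}
The load is defined for all nodes, so \eqref{eq:load} also holds for the last iteration in which $x$ is active.

Let $\psi_i$ be the least integer $j\ge0$ with $\ell_i(x)\le F^{j/2}/4$. While $x$ is active, it is heavy exactly if $\psi_i\ge1$. Each cluster meeting $N(x)$ contributes at most $1$ to the load, so $\ell_1(x)\le\kappa(x)$ and $\psi_1\le h(x)$.

By \eqref{eq:load}, we always have $\psi_{i+1}\le\psi_i+2$. If $x$ is active and not exposed, then, using $F\ge4$,
\[
\ell_{i+1}(x)\le\frac{\ell_i(x)}F+\frac18\le\max\Big\{\frac{2\ell_i(x)}F,\frac14\Big\}\le\max\Big\{\frac{\ell_i(x)}{\sqrt F},\frac14\Big\},
\]
and thus $\psi_{i+1}\le\max\{\psi_i-1,0\}$. Since $\psi$ is never negative, $x$ is heavy and not exposed in at most $h(x)+2e(x)$ iterations. So it is heavy in at most $h(x)+3e(x)$ iterations.

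Finally, $-\log_Fp_i(x)$ is a non-negative integer that starts at $0$. It increases by one when $x$ is heavy, decreases by one when $x$ is light and waiting, and stays unchanged when $x$ is ready. Therefore $x$ is light and waiting at most as often as it is heavy. Adding the two counts proves the lemma.
\end{proof}

Let $D_i=V\setminus W_i$ be the set of nodes that are dominated before iteration $i$. The next lemma is the only place where we use that the distributions are balanced.

\begin{lemma}\label{lem:ready}
For every iteration $i$, we have $\E[w(D_{i+1})]\ge\frac34\,\E[w(R_i)]$.
\end{lemma}

\begin{proof}
Condition on the history before iteration $i$, which determines $R_i$. Let $y\in R_i$, and let $P_y=\varphi_{A(y),i}^{-1}(y)$ be the set of nodes that the current proposal assigns to $y$. If $P_y\ne\emptyset$, then $y\in I_{A(y),i}$. In that case $y$ is marked, because it is light and $p_i(y)=1$. The set $P_y$ depends only on the sample of $A(y)$. So Lemma~\ref{lem:join} and the balance of $\mu_{A(y)}$ give
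\[
\E\big[w(P_y)\cdot\mathbf{1}[y\text{ joins }S]\big]\ \ge\ \tfrac34\,\E[w(P_y)]\ =\ \tfrac34\,w(y).
\]
If $y$ joins $S$, then $P_y\subseteq N[y]\subseteq D_{i+1}$. This is true whether or not the nodes of $P_y$ were dominated earlier. The sets $P_y$ are pairwise disjoint, so summing over $y\in R_i$ proves the claim.
\end{proof}

We now combine the three facts.

\begin{lemma}\label{lem:count}
Let $d$ be the expected weight that is dominated at the end of the phase. Then
\[
40t\cdot w(V)\ \le\ 96(t+F)\,d+2\sum_{x\in V}w(x)h(x).
\]
\end{lemma}

\begin{proof}
In each of the $40t$ iterations, every node is either already dominated, ready, or waiting. Thus
\[
40t\cdot w(V)=\sum_{i=1}^{40t}\E[w(D_i)]+\sum_{i=1}^{40t}\E[w(R_i)]+\sum_{i=1}^{40t}\E[w(W_i\setminus R_i)].
\]
The sets $D_i$ only grow, so each term of the first sum is at most $d$. By Lemma~\ref{lem:ready}, each term of the second sum is at most $\frac43d$. These two sums contribute at most $\frac{280}3td\le96td$. By Lemmas~\ref{lem:waiting} and~\ref{lem:exposed}, the third sum is at most
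\[
\sum_{x\in V}w(x)\big(2h(x)+6\,\E[e(x)]\big)\ \le\ 2\sum_{x\in V}w(x)h(x)+96Fd.\qedhere
\]
\end{proof}

\subsection{Distributed Implementation and Node-Averaged Complexity}

\begin{lemma}\label{lem:time}
$\Phase(t,F)$ can be executed in at most $124t$ rounds, without knowledge of $n$ or $\Delta$.
\end{lemma}

\begin{proof}
In the first $t$ rounds, every node learns the identifiers and shifts of the nodes within distance $t$, and its distances to them. It then chooses its center. In the next $t$ rounds, every node sends its weight and its list of neighbors to its center. The center of $A$ now knows the weighted graph $G[A]$. It computes $\mu_A$ and draws all $40t$ samples. In $t+1$ further rounds, it sends $\mu_A$ and the samples to all nodes of $N[A]$.

Now every node $x$ knows the samples of its own cluster and the distribution $\mu_B$ of every cluster $B$ that meets $N(x)$. Each iteration takes three rounds. First, the active nodes send their values $p_i$ to their neighbors. From these, $x$ computes $\ell_i(x)$ and decides whether it is marked. Second, the marked nodes inform their neighbors. Third, the nodes that join $S$ inform their neighbors. The total is $3t+1+120t\le124t$ rounds.
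\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
We run $\Phase(t,F)$, which always outputs an independent set and takes $O(t)$ rounds. Assume that $n\le F^{t^2}$ or $\Delta\le F^t$, and take expectations also over the clustering. By Lemma~\ref{lem:clustering}, Jensen's inequality, and $F\ge4$,
\[
\E[h(x)]\le1+2\log_F\big(8F^{3t}\big)\le6t+4\le10t.
\]
Lemma~\ref{lem:count} now gives $20t\cdot w(V)\le96(t+F)\,\E[w(N[S])]$. Since $20/96\ge1/5$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove the bound for arbitrary weights $w\ge0$. The theorem is the case $w\equiv1$.

The algorithm proceeds in stages $s=2,3,\dots$. Stage $s$ consists of $14$ executions of $\Phase(2^s,2^s)$, followed by $2^s$ iterations of Luby's algorithm. Each execution and each iteration runs on the subgraph induced by the nodes that have not yet terminated. At its end, the selected nodes join the MIS, their neighbors output that they are not in the MIS, and all these nodes terminate. The schedule is fixed in advance, and stage $s$ takes at most $c\,2^s$ rounds for an absolute constant $c$.

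No remaining node is adjacent to a node of the MIS, and a node that terminates outside the MIS has a neighbor inside. So the output is always correct. Once $2^s$ exceeds a sufficiently large multiple of $\log n$, the iterations of Luby's algorithm in stage $s$ remove all remaining nodes with high probability. The first such stage ends after $O(\log n)$ rounds.

It remains to bound the average. Let $s^*\ge2$ be the least integer such that $t=2^{s^*}$ satisfies $n\le t^{t^2}$ or $\Delta\le t^t$. These conditions say that $t^2\log t\ge\log n$ or $t\log t\ge\log\Delta$, so $2^{s^*}=O(\tau(n,\Delta))$. The hypothesis of Theorem~\ref{thm:tradeoff} holds with $t=F=2^s$ for every $s\ge s^*$ and every induced subgraph of $G$. Hence each phase of such a stage removes, in expectation, at least $1/10$ of the remaining weight, regardless of what happened earlier.

Let $V_s$ be the set of nodes that remain at the start of stage $s$. Since $(9/10)^{14}<1/4$, we have $\E[w(V_{s^*+j})]\le4^{-j}w(V)$ for all $j\ge0$. Therefore
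\[
\sum_{v\in V}w(v)\,\E[T_v]\ \le\ \sum_{s\ge2}c\,2^s\,\E[w(V_s)]\ \le\ c\,w(V)\Big(2^{s^*}+\sum_{j\ge0}2^{s^*+j}4^{-j}\Big)\ =\ 3c\,2^{s^*}w(V).
\]
This is $O(\tau(n,\Delta))\cdot w(V)$, as required.
\end{proof}

Corollary~\ref{cor:tight} follows from Theorems~\ref{thm:main} and~\ref{thm:bgko}. With the weights $w(v)=\deg(v)$, the same proof bounds the \emph{edge-averaged} complexity of \cite{BGKO22} by $O(\tau(n,\Delta))$. Indeed, an edge $\{u,v\}$ finishes at time $\max\{T_u,T_v\}\le T_u+T_v$.

\section{A Lower Bound for the Trade-off}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. The graph is the KMW graph~\cite{KMW16} (see also \cite{CL21}) with the modification of \cite{BGKO22}, which adds edges inside the node classes. Most nodes belong to one large class. The added edges prevent the small classes from dominating many of them, and the nodes of the large class rarely select themselves because they look like the nodes of a small class.

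Set $k=t+2$. Note that $\beta\ge4(k+1)$.

\subsection{The Construction}

\subparagraph{Classes.}
The classes are indexed by words over $\{0,\dots,k\}$. Each class $\sigma$ has a \emph{rank} $\rho(\sigma)$, and each non-empty word also has a \emph{special label} $s(\sigma)$. The empty word $\epsilon$ is a class of rank $0$. If $\rho(\sigma)\le k$, then for every $j\in\{0,\dots,k\}$ other than the special label of $\sigma$, there is a child class $\sigma j$ with
\[
s(\sigma j)=j+1\qquad\text{and}\qquad\rho(\sigma j)=\max\{\rho(\sigma),j\}+1.
\]
We have $|\sigma|\le\rho(\sigma)\le k+1$ and $s(\sigma)\le\rho(\sigma)$. We write $(j)$ for the word with the single letter $j$.

\subparagraph{The base graph.}
Class $\sigma$ has $2^{|\sigma|}\beta^{2k+2-|\sigma|}$ nodes. For every child $\sigma j$ of $\sigma$, we add edges such that:
\begin{itemize}
\item each node of $\sigma$ has $2\beta^j$ neighbors in $\sigma j$, and it gives these edges the label $j$;
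\item each node of $\sigma j$ has $\beta^{j+1}$ neighbors in $\sigma$ and $\beta^{j+1}$ neighbors in $\sigma j$, and it gives all these edges the label $j+1$.
\end{itemize}
The class sizes allow us to do this with disjoint complete bipartite graphs, namely copies of $K_{\beta^{j+1},2\beta^j}$ between $\sigma$ and $\sigma j$, and copies of $K_{\beta^{j+1},\beta^{j+1}}$ inside $\sigma j$. The labels are used only in the analysis.

A node of rank at most $k$ has exactly $2\beta^j$ edges of label $j$ for every $j\in\{0,\dots,k\}$. All degrees are at most $D:=\beta^{k+2}$. The fraction of nodes outside class $\epsilon$ is at most
\[
\sum_{i\ge1}\Big(\frac{2(k+1)}\beta\Big)^i\le\frac{4(k+1)}\beta,
\]
and the same sum shows that there are at most $2\beta^{2k+2}$ nodes in total.

\subparagraph{Removing most short cycles.}
Let $M=D^{k+3}$ and $Q=2\beta M^2$. Replace each node by $Q$ copies, and replace each edge by an independent uniformly random perfect matching between the copies of its endpoints. This preserves the number of neighbors that a node has in each class.

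Call a node \emph{good} if its ball of radius $k+1$ induces a tree. A breadth-first search of this ball reveals fewer than $M$ edges. Each newly revealed edge leads to a previously seen node with probability at most $M/(Q-M)$. So a node fails to be good with probability at most $M^2/(Q-M)\le1/\beta$. We fix an outcome $G$ in which at most a $1/\beta$ fraction of the nodes are not good. It has $n=\beta^{O(t^2)}$ nodes and maximum degree $\beta^{O(t)}$.

\subsection{Indistinguishability and Domination}

Let $\mathcal{T}$ be the infinite tree whose nodes have classes and the same numbers of neighbors in each class as above. The ball of radius $k+1$ around a good node of $G$ is isomorphic, with classes, to the ball around any node of the same class in $\mathcal{T}$.

\begin{lemma}\label{lem:views}
In $\mathcal{T}$, the balls of radius $k$ around nodes of the classes $\epsilon$ and $(0)$ are isomorphic as unlabeled rooted trees.
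\end{lemma}

\begin{proof}
Let $U_0(\sigma)$ be the same symbol for all classes. For $d\ge1$, let $U_d(\sigma)$ be the multiset of the values $U_{d-1}$ over the neighbors of a node of class $\sigma$. By induction, $U_d(\sigma)$ determines $U_{d-1}(\sigma)$. It also determines the unlabeled ball of radius $d$: one expands the multisets recursively, and at each non-root node deletes one entry that corresponds to its parent.

Write $\sigma\sim_r\sigma'$ if $\sigma=\alpha z$ and $\sigma'=\alpha'z$ for classes $\alpha,\alpha'$ of rank at most $r$ and a word $z$, where either $z$ is empty, or its first letter $j$ satisfies $\rho(\alpha j)=\rho(\alpha'j)$. Note that $\sigma\sim_r\sigma'$ implies $\sigma\sim_{r+1}\sigma'$. We show by downward induction on $r$ that
\[
\sigma\sim_r\sigma'\quad\Longrightarrow\quad U_{k+1-r}(\sigma)=U_{k+1-r}(\sigma').
\]
This is trivial for $r=k+1$. For $1\le r\le k$, it suffices to match the neighbors of the two nodes such that matched neighbors have classes related by $\sim_{r+1}$.

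If $z$ is non-empty, then $\sigma$ and $\sigma'$ have the same rank and the same special label. We match parent class to parent class, own class to own class, and $\sigma j$ to $\sigma'j$. The numbers of neighbors agree, and all matched classes are related by $\sim_r$.

If $z$ is empty, then both classes have rank at most $r\le k$, and we match edges with equal labels. An edge with label $j\le r$ leads to a class of rank at most $r+1$, and any two such classes are related by $\sim_{r+1}$. A label $j>r$ is special for neither class. These edges lead to $\sigma j$ and $\sigma'j$, which both have rank $j+1$ and are therefore related by $\sim_r$.

This completes the induction. Since $\epsilon$ and $(0)$ have rank at most $1$, the case $r=1$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Consider a $t$-round algorithm that outputs an independent set on $G$. We may let it know $n$ and $\Delta$, and let each node know the identifiers of its neighbors, in the order of its ports. We order the ports by these identifiers. The output of a node is then a function of its ball of radius $t+1$, labeled with identifiers and random strings.

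We turn the algorithm into a rule that can be applied to both $G$ and $\mathcal{T}$. Each node draws its identifier independently and uniformly from $\{1,\dots,n^3\}$ and runs the algorithm. A node is not selected if the algorithm is undefined on its view. Finally, every selected node with a selected neighbor withdraws. This rule has radius $k$, commutes with isomorphisms, and always produces an independent set. On $G$, it agrees with the algorithm whenever the identifiers are distinct, which happens with probability at least $1/2$. So it suffices to bound the expected fraction of $G$ that the rule dominates.

Let $a_\sigma$ be the probability that the rule selects a given node of class $\sigma$ in $\mathcal{T}$. Each component of the subgraph induced by class $(j)$ is a $\beta^{j+1}$-regular tree. After deleting the edges of such a component, its nodes are the roots of disjoint isomorphic trees. Regard all random choices in such a tree as a single label of its root. Then Lemma~\ref{lem:fiid} applies to the component and gives
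\[
a_{(j)}=O\Big(\frac{(j+1)\log\beta}{\beta^{j+1}}\Big).
\]
By Lemma~\ref{lem:views}, we have $a_\epsilon=a_{(0)}$. Hence a good node of class $\epsilon$ in $G$ is dominated with probability at most
\[
a_\epsilon+\sum_{j=0}^k2\beta^ja_{(j)}=O\Big(\frac{k^2\log\beta}\beta\Big).
\]
All other nodes together form an $O(k/\beta)$ fraction of $G$. Since $k\le3t$, the theorem follows.
\end{proof}

\section{Open Questions}\label{sec:open}

The lower bound $\Omega(\tau(n,\Delta))$ also holds for the node-averaged complexity of maximal matching~\cite{BGKO22}, and for constant-factor approximations of maximum matching and minimum vertex cover~\cite{KMW16}. Our result does not settle these problems. On the line graph, Theorem~\ref{thm:tradeoff} dominates a constant fraction of any \emph{known} weight function, but the edges of a maximum matching are not known. A positive answer to the next question would give a constant-factor approximation of maximum matching in expectation.

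\begin{oq}
Can $O(\sqrt{\log n/\log\log n})$ rounds produce an independent set that dominates \emph{each} node with constant probability?
\end{oq}

Our algorithm collects the topology of each cluster at its center, and it sends descriptions of probability distributions to the nodes. Both steps use large messages.

\begin{oq}
What is the node-averaged complexity of MIS in the \CONGEST{} model, where messages have $O(\log n)$ bits?
\end{oq}

We use randomness both for the clustering and for the competition. On bounded-degree trees, the results of \cite{BBKOS23} show that problems of worst-case complexity $O(\log n)$ lose at most a factor $O(\log^*n)$ in node-averaged complexity when randomness is not allowed. We do not know a comparable statement for MIS in general graphs.

\begin{oq}
Does MIS have deterministic node-averaged complexity $O(\log^{1-\varepsilon}n)$ for some $\varepsilon>0$?
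\end{oq}

\end{document}
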